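\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\fH{\mathfrak H}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\un{\mathbf 1}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ul}{{\rm uloc}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Tr}{Tr}

\title[Representability of positive densities]{Representability of positive densities by form bounded potentials in dimension three}
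\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the positive densities on $\R^3$ that are the density of a possibly mixed ground state of $N$ electrons in some external potential. The criterion is a capacitary condition on $|\nabla\log\rho|^2$, and it depends neither on $N$ nor on the strength of the Coulomb repulsion. The potential is unique up to a constant, and it is in $L^p_\loc$, $p\ge 3/2$, exactly when $\Delta\sqrt\rho/\sqrt\rho$ is. In particular, every nowhere vanishing ground state density of a molecule has an exact Kohn--Sham potential. The proof combines trace inequalities with a weighted estimate for the Hodge projector.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives a three-dimensional counterpart of the following theorem of Sutter, Penz, Ruggenthaler, van Leeuwen and Giesbertz \cite{SPRLG}.

\begin{thm}\label{thm:1D}
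Fix a bounded pair interaction on the circle $\R/\mathbb Z$, and let $\rho\in H^1(\R/\mathbb Z)$ be a strictly positive function of integral $N$. There is a distribution $v\in H^{-1}(\R/\mathbb Z)$ such that $\rho$ is the density of a possibly mixed ground state of $N$ fermions in the external potential $v$.
\end{thm}

Deciding which functions are ground state densities is the \emph{$v$-representability problem} of density functional theory. It goes back to Hohenberg and Kohn \cite{HK}, and its mathematical framework is due to Lieb \cite{Lieb}; see \cite{LLS} for a survey. The Kohn--Sham method \cite{KS} presupposes part of the answer: the ground state density of interacting electrons should also be a ground state density of non-interacting electrons, in another potential.

The representable densities form a dense set \cite{Lieb}, but not every density is representable \cite{EE}, and mixed states cannot be dispensed with \cite{Levy,Lieb}. The problem is solved on lattices \cite{CCR}, and approximate potentials are constructed in \cite{Gar}. On an interval, Corso \cite{Corso} has obtained a complete characterization. The one-dimensional results rely on the embedding $H^1\subset L^\infty$, which makes the positive densities an open set. This fails in dimension three, where we know of no earlier criterion for $N$ interacting electrons.

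We use the following class of potentials, studied by Maz'ya and Verbitsky \cite{MVacta,MVinv}.

\begin{defi}
A real distribution $v$ on $\R^3$ is \emph{locally form small} if for every ball $B$ and every $\eps>0$ there is a constant $C(B,\eps)$ such that
\begin{equation}\label{small}
\forall\phi\in C_c^\infty(B)\colon\quad \bigl|\la v,|\phi|^2\ra\bigr|\le \eps\|\nabla\phi\|^2+C(B,\eps)\|\phi\|^2 .
\end{equation}
It is \emph{form small} if $C(B,\eps)$ can be chosen independent of $B$. It is \emph{admissible} if it is locally form small and $-\Delta+v$ is bounded below on $C^\infty_c(\R^3)$.
\end{defi}

Functions in $L^{3/2}_\loc$ are locally form small. Functions in Lieb's class $L^{3/2}+L^\infty$ are form small, hence admissible. We fix integers $N,q\ge1$ and a coupling constant $\lambda\ge0$. For admissible $v$, the operator
$$H^N_v=\sum_{i=1}^N\bigl(-\Delta_{x_i}+v(x_i)\bigr)+\lambda\sum_{i<j}\frac1{|x_i-x_j|}$$
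is defined on $\bigwedge^NL^2(\R^3;\C^q)$ as a sum of closed quadratic forms (see \S\ref{sub:forms}). Let $E_N$ be the bottom of its spectrum. A \emph{state} is a non-negative operator $\Gamma$ of trace one. It has a one-particle density $\rho_\Gamma$, summed over spin, and an energy $\cE_v(\Gamma)=\Tr H_v^N\Gamma$. It is a \emph{ground state} if $\cE_v(\Gamma)=E_N$.

\begin{defi}
A \emph{density} is a function $\rho\ge0$ with $\sqrt\rho\in H^1(\R^3)$ and $\int\rho=N$. It is \emph{positive} if $\log\rho$ is locally bounded. An admissible potential $v$ \emph{represents} $\rho$ if $\rho=\rho_\Gamma$ for some ground state $\Gamma$ of $H^N_v$ with finite kinetic energy.
\end{defi}

For a positive density we set
$$s=\sqrt\rho,\qquad b=\frac{\nabla s}{s},\qquad v_\rho=\frac{\Delta s}{s}:=\dive b+|b|^2 .$$
For one particle, $v_\rho$ is the only candidate up to a constant. Our main result says that for any number of particles only a locally square integrable correction is needed.

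\begin{theo}\label{thm:A}
For a positive density $\rho$ on $\R^3$, the following properties are equivalent:
\begin{enumerate}[i)]
\item $\rho$ is represented by an admissible potential;
\item $|\nabla\log\rho|^2$ is locally form small;
\item locally uniformly in $x\in\R^3$,
$$\lim_{r\to0}\ \sup_{\cU\subset B(x,r)\ \rm open}\ \frac1{\capa(\cU)}\int_\cU|\nabla\log\rho|^2=0 .$$
\end{enumerate}
The representing potential is then unique up to an additive constant. It can be written $v=v_\rho-e$ with $0\le e\in L^2_\loc$.
\end{theo}

Our second result treats potentials that are functions. To control them at infinity we use the Harnack condition
\begin{equation}\label{H}\tag{H}
\exists C\ \ \forall x\in\R^3\colon\quad \sup_{B(x,1)}\rho\le C\inf_{B(x,1)}\rho .
\end{equation}

\begin{theo}\label{thm:B}
Let $\rho$ be a positive density and let $3/2\le p\le\infty$.
\begin{enumerate}[a)]
\item $\rho$ is represented by an admissible potential in $L^p_\loc$ if and only if $v_\rho\in L^p_\loc$.
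\item If \eqref{H} holds, $\rho$ is represented by a potential in $L^p+L^\infty$ if and only if $v_\rho\in L^p+L^\infty$.
\end{enumerate}
\end{theo}

For instance, every nowhere vanishing density of class $C^2$ is represented by a locally bounded potential. This potential is bounded if $|\nabla\rho|+|\Delta\rho|\le C\rho$. None of the criteria involves $\lambda$, so we obtain the existence of Kohn--Sham potentials.

\begin{cor}\label{cor:KS}
Let $v\in L^2+L^\infty$, for example the Coulomb potential of finitely many nuclei, and let $\rho$ be the density of a ground state of $H^N_v$ with $\lambda=1$. If the continuous function $\rho$ has no zero, then it is represented for $\lambda=0$ by an admissible potential in $L^2_\loc$, unique up to a constant.
\end{cor}

The spherical average of the ground state density of a neutral atom is the density of a mixed ground state, and it has no zero \cite{FHHS}. The corollary therefore applies to it. We prove nothing about densities with zeros, nor about the decay of the potential at infinity.

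For the implication i)$\Rightarrow$iii) we use the idea by which Maz'ya and Verbitsky \cite{MVacta}, and Carron and Lansade \cite{CL} on weighted manifolds, characterize form bounded distributions. A test function is factored through a power of an equilibrium potential, and the factors are controlled by a Hardy inequality and a weighted bound for the Hodge projector. We apply this to the wave function, viewed as a Hilbert space valued function of one electron. This implication is also the first step in both directions of Theorem~\ref{thm:B}.

For the converse we work on the weighted space $(\R^3,\rho\,dx)$ and penalize the constraint $\rho_\Gamma=\rho$. Penalization is a familiar numerical device \cite{ZMP}. With our choice of penalty, the wave function divided by $\sqrt\rho$ solves a Ginzburg--Landau system, and minimality gives a trace inequality for its potential, with constant exactly $1$. Bochner's identity and a refined Kato inequality improve this critical estimate to an $L^2$ bound. This last idea comes from the theory of stable harmonic maps into spheres \cite{SU}. Karpukhin and Stern \cite{KSt} use related arguments for Ginzburg--Landau approximations and for eigenvalue optimization of one-body operators.

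Section 2 contains the factorization, and Section 3 the equation satisfied by a ground state as a function of one particle. The penalized problem is studied in Section 4, and the theorems are proved in Section 5. The estimate for Ginzburg--Landau systems is given in an appendix.

\section*{Notation}

The $L^2$ norm is written $\|\cdot\|$. Functions may take values in a separable Hilbert space $\fH$; its norm is $|\cdot|$, and $\la\cdot,\cdot\ra$ is the real part of its scalar product. The subscript $c$ means compact support. The space $L^r_\ul$ consists of the functions whose $L^r$ norms on unit balls are uniformly bounded. We fix real smooth functions $\eta_1,\tilde\eta_1$ with $\eta_1^2+\tilde\eta_1^2=1$, where $\eta_1$ has compact support and equals $1$ near $0$, and we set $\eta_L=\eta_1(\cdot/L)$.

From now on $B=B(x_0,1)$ and $jB=B(x_0,j)$. A constant is called \emph{local} if it depends on $x_0$ only through the oscillation of $\log\rho$ on $5B$ and the constants $C(5B,\eps)$ of the distributions assumed to satisfy \eqref{small}. Local constants stay bounded when $x_0$ ranges over a compact set. They stay bounded on $\R^3$ in the \emph{uniform case}, that is, when \eqref{H} holds and these distributions are form small.

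\section{A factorization given by equilibrium potentials}

The results of this section are known; see \cite{MVark,MVacta} and \cite{CL}. We give them in the form in which they will be used.

\subsection{Capacity}
Let $\dot H^1=\{\phi\in L^6(\R^3):\nabla\phi\in L^2\}$. The capacity of a bounded open set $\cU$ is the infimum of $\|\nabla\phi\|^2$ over the $\phi\in\dot H^1$ with $\phi\ge1$ on $\cU$. It is attained by the equilibrium potential of $\cU$. This function equals $1$ on $\cU$, and it is the Newtonian potential of a positive measure carried by $\overline\cU$. The Sobolev inequality gives $|\cU|^{1/3}\le C\capa(\cU)$, so that
\begin{equation}\label{vol}
|\cU|\le Cr^2\capa(\cU)\qquad\text{if }\cU\subset B(x_0,r).
\end{equation}
We also recall Maz'ya's criterion \cite{Mazya}. If $w\ge0$ satisfies $\int_\cU w\le a\capa(\cU)$ for every bounded open set $\cU$, then
\begin{equation}\label{mazya}
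\forall\phi\in C^\infty_c(\R^3)\colon\quad\int w|\phi|^2\le4a\|\nabla\phi\|^2 .
\end{equation}

\subsection{The Hodge projector with a weight}
For $\beta\in C_c^\infty(\R^3;\fH^3)$, let $\varphi_\beta$ be the solution of $\Delta\varphi_\beta=\dive\beta$ that tends to zero at infinity. The Hodge projector is the map $\Pi\colon\beta\mapsto\nabla\varphi_\beta$.

\begin{prop}\label{prop:factor}
Let $\cU$ be a bounded open set and let $\beta\in C_c^\infty(\cU;\fH^3)$. There is a smooth function $h>0$ such that $h$ and $\varphi_\beta/h$ belong to $\dot H^1$, and
$$\|\nabla h\|^2\le\capa(\cU),\qquad\|\nabla(\varphi_\beta/h)\|\le C\|\beta\| ,$$
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Let $h$ be the equilibrium potential of $\cU$, mollified at a scale so small that $h=1$ on the support of $\beta$. The first estimate is clear, and $h$ is still the Newtonian potential of a compactly supported positive measure.

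For every ball $\mathcal B$ and every $y\in\R^3$ we have
$$\Bigl(\fint_{\mathcal B}|x-y|^{-2}dx\Bigr)^{1/2}\le C\inf_{x\in\mathcal B}|x-y|^{-1}.$$
By Minkowski's inequality, $\fint_{\mathcal B}h^2\le C^2\inf_{\mathcal B}h^2$. Hence $h^{-2}$ is an $A_2$ weight with an absolute constant. The entries of $\Pi$ are second order Riesz transforms, so by \cite{CF}, with $\varphi=\varphi_\beta$,
$$\int|\nabla\varphi|^2h^{-2}\le C\int|\beta|^2h^{-2}=C\|\beta\|^2 .$$
Since $h$ is superharmonic, $\Delta h^{-2}\ge6h^{-4}|\nabla h|^2$. We multiply by $|\varphi|^2$ and integrate by parts. There is no term at infinity, because $\varphi=O(|x|^{-2})$ and $\nabla h^{-2}=O(|x|)$. We get
$$6\int|\varphi|^2\frac{|\nabla h|^2}{h^4}\le4\int|\varphi||\nabla\varphi|\frac{|\nabla h|}{h^3},$$
which gives the Hardy inequality $\|\varphi h^{-2}\nabla h\|\le\frac23\|h^{-1}\nabla\varphi\|$. The two estimates bound the two terms of $\nabla(\varphi/h)$.
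\end{proof}

\section{Ground states as functions of one particle}

\subsection{Quadratic forms}\label{sub:forms}
Let $v$ be locally form small. The form $v[\phi,\phi']=\la v,\la\phi,\phi'\ra\ra$ extends by continuity to $\fH$-valued functions $\phi\in H^1_\loc$, $\phi'\in H^1_c$. If $v_n$ are mollifications of $v$, the continuity of translations in $H^1$ gives
\begin{equation}\label{moll}
v[\phi,\phi']=\lim_n\int v_n\la\phi,\phi'\ra .
\end{equation}
Thus $v[\phi,\phi']$ depends only on the function $\la\phi,\phi'\ra$. We set
$$Q_v[\phi,\phi']=\int\la\nabla\phi,\nabla\phi'\ra+v[\phi,\phi'],\qquad Q_v[\phi]=Q_v[\phi,\phi].$$
For real smooth $\eta$, with $\eta$ or $\phi$ compactly supported,
\begin{equation}\label{IMS}
Q_v[\eta\phi]=Q_v[\phi,\eta^2\phi]+\int|\nabla\eta|^2|\phi|^2 .
\end{equation}

Assume now that $v$ is admissible. Let $\eta^2+\tilde\eta^2=1$, both functions being smooth and $\eta$ having compact support. Adding the identities \eqref{IMS} for $\eta$ and $\tilde\eta$, we get $Q_v[\eta\phi]\le Q_v[\phi]+C\|\phi\|^2$ on $H^1_c$. Together with \eqref{small}, this gives a local constant $C$ such that
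\begin{equation}\label{locH1}
\|\phi\|^2_{H^1(4B)}\le C\bigl(Q_v[\phi]+C\|\phi\|^2\bigr).
\end{equation}
It follows that $Q_v$ is closable. Indeed, if $(\phi_n)$ is Cauchy for the form norm and tends to $0$ in $L^2$, it tends to $0$ in $H^1_\loc$. Then $Q_v[\phi_n,\phi_m]\to0$ for each fixed $m$, which forces $Q_v[\phi_n]\to0$.

We write $\cD_v\subset H^1_\loc$ for the domain of the closure. The multiplications by $\eta_L$, $L\ge1$, are uniformly bounded on $\cD_v$, so they converge strongly to the identity. The form of $H^N_v$ is the sum of the closed forms $Q_v$ in each variable and of the non-negative Coulomb form. Multiplying by $\prod_i\eta_L(x_i)$, we see that the antisymmetric functions in $H^1_c$ are a core for it.

\begin{lem}\label{lem:same}
Let $\Gamma,\Gamma'$ be states with finite kinetic energy and the same density. If $\cE_v(\Gamma)<\infty$, then $\cE_v(\Gamma')-\cE_v(\Gamma)=\cE_0(\Gamma')-\cE_0(\Gamma)$.
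\end{lem}

\begin{proof}
Write $\Gamma=\sum_k|\Psi_k\ra\la\Psi_k|$ and define
\begin{equation}\label{psi}
\psi(x)=\sqrt N\,\bigl(\Psi_k(x,\cdot)\bigr)_k\in\fH:=\C^q\otimes{\textstyle\bigwedge^{N-1}}L^2(\R^3;\C^q)\otimes\ell^2 .
\end{equation}
Then $|\psi|^2=\rho_\Gamma$, and the one-body part of $\cE_v(\Gamma)$ is $Q_v[\psi]$. Define $\psi'$ in the same way. By \eqref{moll},
$$Q_v[\eta_L\psi']-Q_v[\eta_L\psi]=\|\nabla(\eta_L\psi')\|^2-\|\nabla(\eta_L\psi)\|^2 .$$
Hence $\eta_L\psi'$ is bounded in $\cD_v$, so $\psi'\in\cD_v$, and we can let $L\to\infty$.
\end{proof}

\subsection{The one-particle equation}\label{sub:slice}
Let $v$ be admissible, let $\Gamma$ be a ground state of $H_v^N$, and let $\psi$ be given by \eqref{psi}. We set $\mu=E_N-E_{N-1}$ and consider the non-negative operators on $\fH$
$$A=H_v^{N-1}-E_{N-1},\qquad W(x)=\lambda\sum_{j=2}^N\frac1{|x-x_j|}.$$
When $N=1$, we take $A=W=0$ and $E_0=0$. Hardy's inequality in the variable $x$ gives
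\begin{equation}\label{hardyW}
\forall\phi\in H^1(\R^3;\fH)\colon\quad\|W\phi\|\le2\lambda N\|\nabla\phi\| .
\end{equation}

Each $\Psi_k$ solves $H_v^N\Psi_k=E_N\Psi_k$. The form of $H^N_v$ is invariant under permutations, so the weak form of this equation also holds against test functions that are antisymmetric only in $x_2,\dots,x_N$. Therefore
\begin{equation}\label{slice}
Q_v[\psi,\varphi]+\int\la A^{1/2}\psi,A^{1/2}\varphi\ra+\int\la W^{1/2}\psi,W^{1/2}\varphi\ra=\mu\int\la\psi,\varphi\ra
\end{equation}
for every $\fH$-valued $\varphi\in\cD_v$ such that $A^{1/2}\varphi$ and $W^{1/2}\varphi$ are in $L^2$.

\begin{lem}\label{lem:local}
Let $\Lambda\ge0$ be such that $Q_v[\phi]\ge(\mu-\Lambda)\|\phi\|^2$ on $\cD_v$.
\begin{enumerate}[a)]
\item For real $\eta\in C_c^\infty(\R^3)$,
$$Q_v[\eta\psi]-\mu\|\eta\psi\|^2+\|\eta A^{1/2}\psi\|^2\le\int|\nabla\eta|^2|\psi|^2 .$$
\item With a constant depending only on $\Lambda$, $\lambda$ and $N$,
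$$\int_{2B}\bigl(|A\psi|^2+|W\psi|^2\bigr)\le C\|\psi\|^2_{H^1(4B)} .$$
\item The function $f=(\mu-A-W)\psi\in L^2_\loc$ satisfies $Q_v[\psi,\varphi]=\int\la f,\varphi\ra$ for all $\varphi\in H^1_c(\R^3;\fH)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a), take $\varphi=\eta^2\psi$ in \eqref{slice} and use \eqref{IMS}. With $w=|\nabla\eta|^2+\Lambda\eta^2$, it follows that $\|\eta A^{1/2}\psi\|^2\le\int w|\psi|^2$. In particular $\int_{3B}|A^{1/2}\psi|^2\le C\int_{4B}|\psi|^2$.

Next let $A_n=A\un_{[0,n]}(A)$ and take $\varphi=\eta^2A_n\psi$. By \eqref{IMS} applied to $A_n^{1/2}\psi$,
$$\|\eta A_n\psi\|^2\le\int w|A^{1/2}\psi|^2+\|\eta W\psi\|\,\|\eta A_n\psi\| .$$
Choose $\eta\in C_c^\infty(3B)$ equal to $1$ on $2B$, use \eqref{hardyW}, and let $n\to\infty$. This proves b). Finally c) follows by testing \eqref{slice} with $\un_{[0,n]}(A)\varphi$.
\end{proof}

The next formula is due to Levy, Perdew and Sahni \cite{LPS}; see also \cite{HO}.

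\begin{prop}\label{prop:LPS}
Suppose that $\rho=\rho_\Gamma$ is a positive density, and let $u=\psi/s$. Then
$$v=v_\rho+\mu-|\nabla u|^2-\la(A+W)u,u\ra .$$
\end{prop}

\begin{proof}
The functions $\psi$ and $s^{\pm1}$ belong to $H^1_\loc\cap L^\infty_\loc$. So for real $\zeta\in C_c^\infty$ we may take $\varphi=\zeta u/s$ in Lemma~\ref{lem:local}-c). Since $|u|=1$, we have $\la\psi,\varphi\ra=\zeta$ and
$$\la\nabla\psi,\nabla\varphi\ra=b\cdot\nabla\zeta-|b|^2\zeta+|\nabla u|^2\zeta .$$
By \eqref{moll}, $v[\psi,\varphi]=\la v,\zeta\ra$, and the formula follows.
\end{proof}

\section{Trace inequalities for a penalized problem}

Throughout this section $\rho$ is a positive density such that $|b|^2$ is locally form small. Then multiplication by $s^{\pm1}$ is continuous on $H^1_\loc$. Moreover $v_\rho$ is admissible, with
$$Q_{v_\rho}[\phi]=\int|\nabla\phi-b\phi|^2=\int|\nabla(\phi/s)|^2\rho .$$
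If $V\in L^3_\loc$ is bounded below, then $v_\rho+V$ is admissible too. Using the cut-off functions $\eta_L$, we see that $\cD_{v_\rho+V}$ consists of the $\phi\in L^2\cap H^1_\loc$ for which the above integral and $\int|V||\phi|^2$ are finite.

\subsection{Trial states}\label{sub:trial}
Let $\phi_1,\dots,\phi_N\in H^1\cap\cD_v$ be orthonormal in $L^2(\R^3;\C)$, and let $\Gamma$ be the projection on their Slater determinant, all spins being equal. The exchange term lowers the energy, and Hardy's inequality gives $\int|\phi_j(y)|^2|x-y|^{-1}dy\le2\|\nabla\phi_j\|$. Hence
\begin{equation}\label{slater}
\cE_v(\Gamma)\le\sum_{j=1}^NQ_v[\phi_j]+2\lambda N\sum_{j=2}^N\|\nabla\phi_j\| .
\end{equation}

We recall the construction of Harriman and Lieb \cite{Har,Lieb}. For a normalized $\phi\in H^1$, let $\vartheta(t)=\int_{\{x^1<t\}}|\phi|^2$, where $x^1$ is the first coordinate. Then $\|\vartheta'\|_\infty\le\frac12\|\vartheta''\|_{L^1}\le\|\nabla\phi\|$. The functions
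$$\phi^{(j)}(x)=\phi(x)\exp\bigl(2\pi ij\,\vartheta(x^1)\bigr),\qquad j=1,\dots,N,$$
are orthonormal, and their Slater determinant defines a state $\Gamma^\phi$ of density $N|\phi|^2$.

Let $\phi_0=s/\sqrt N$, and let $\cS$ be the complex span of the $\phi_0^{(j)}$. When $\phi$ ranges over the unit sphere of $\cS$, the functions $\phi^{(j)}/s$ are uniformly bounded and uniformly Lipschitz. So there is a constant $C_0=C_0(\rho,N,\lambda)$ such that
\begin{equation}\label{C0}
\forall\phi\in\cS,\ \|\phi\|=1\colon\quad \|\nabla\phi\|+Q_{v_\rho}[\phi]+\cE_{v_\rho}(\Gamma^\phi)\le C_0 .
\end{equation}
We enlarge $C_0$ so that also $\cE_{v_\rho}(\Gamma^{\phi_0})\le C_0$.

\subsection{The penalized problem}
For $0<\eps\le1$ we consider the non-negative functional
$$\mathcal F_\eps(\Gamma)=\cE_{v_\rho}(\Gamma)+\frac1{2\eps}\int\frac{(\rho_\Gamma-\rho)^2}{\rho}.$$
Both terms are lower semicontinuous for the trace norm, and $\mathcal F_\eps(\Gamma^{\phi_0})\le C_0$.

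\begin{lem}\label{lem:compact}
The states with $\mathcal F_1(\Gamma)\le C_0$ form a compact set for the trace norm.
\end{lem}

\begin{proof}
Choose a continuous function $U\ge0$ that tends to infinity at infinity and satisfies $\int U^2\rho<\infty$. For these states, $\int U\rho_\Gamma\le(\int U^2\rho)^{1/2}(\int\rho_\Gamma^2/\rho)^{1/2}$ is bounded. Hence $\Tr H^N_{v_\rho+U}\Gamma$ is bounded. By \eqref{locH1} and Rellich's theorem, the operator $H^N_{v_\rho+U}$ has compact resolvent, which gives the result.
\end{proof}

Thus $\mathcal F_\eps$ has a minimizer $\Gamma_\eps$. We set
$$V=V_\eps=\frac1\eps\Bigl(\frac{\rho_{\Gamma_\eps}}\rho-1\Bigr),\qquad v=v_\rho+V .$$
We have $V\ge-1/\eps$. Also $V\in L^3_\loc$, by \eqref{locH1} and the Sobolev inequality. Finally
\begin{equation}\label{mean}
\int V\rho=0,\qquad\int V\rho_{\Gamma_\eps}=\eps\int V^2\rho\ge0 .
\end{equation}

Let $\Gamma'$ be the projection on an antisymmetric function in $H^1_c$, so that $\mathcal F_\eps(\Gamma')<\infty$. Differentiating $\mathcal F_\eps((1-\tau)\Gamma_\eps+\tau\Gamma')$ at $\tau=0$, we get $\cE_v(\Gamma')\ge\cE_v(\Gamma_\eps)$. These functions form a core, so \emph{$\Gamma_\eps$ is a ground state of $H_v^N$}. By \eqref{mean},
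\begin{equation}\label{EN}
0\le\cE_{v_\rho}(\Gamma_\eps)\le E_N\le2C_0 .
\end{equation}
We use the notation of \S\ref{sub:slice} for this ground state, and we set
$$u=\psi/s,\qquad e=e_\eps=\mu-V=\frac{1+\eps\mu-|u|^2}{\eps}.$$

\begin{lem}\label{lem:max}
We have $e\ge0$ and $\mu\ge0$. In particular $u$ and $V$ are bounded.
\end{lem}

\begin{proof}
Let $t>0$ satisfy $t^2>1+\eps\mu$, and let $\chi(r)=(1-t/r)_+$. Since $\chi$ and $r\chi'(r)$ take values in $[0,1]$, the function $\varphi=\chi(|u|)\psi$ may be used in \eqref{slice}. We have
$$Q_{v_\rho}[\psi,\varphi]=\int\Bigl(\chi(|u|)|\nabla u|^2+|u|\chi'(|u|)\bigl|\nabla|u|\bigr|^2\Bigr)\rho\ge0,$$
and the terms containing $A$ and $W$ are non-negative. Hence $\int e\,\chi(|u|)|\psi|^2\ge0$. But $e<0$ where $|u|>t$, so $|u|\le t$ almost everywhere. Since $\int|u|^2\rho=\int\rho$, every such $t$ is at least $1$. Thus $\mu\ge0$ and $|u|^2\le1+\eps\mu$.
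\end{proof}

\subsection{A trace inequality with constant one}

\begin{prop}\label{prop:trace}
There is a constant $\Lambda$, independent of $\eps$, such that $\mu\le\Lambda$ and
\begin{equation}\label{trace}
\forall\phi\in\cD_{v_\rho}\colon\quad\int e_\eps|\phi|^2\le\int|\nabla\phi-b\phi|^2+\Lambda\|\phi\|^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{EN}, $H_v^N\ge0$. Testing this on $\Gamma^\phi$ and using \eqref{C0}, we get $\int V|\phi|^2\ge-C_0$ on the unit sphere of $\cS$. The trace of this Hermitian form on $\cS$ is
$$\sum_j\int V\bigl|\phi_0^{(j)}\bigr|^2=\int V\rho=0 .$$
Hence we also have $\int V|\phi|^2\le NC_0$ on the unit sphere of $\cS$.

Now let $\phi_1\in C_c^\infty(\R^3)$ be normalized. Since $\dim\cS=N$, we can find $\phi_2,\dots,\phi_N\in\cS$ such that $\phi_1,\dots,\phi_N$ are orthonormal. By \eqref{slater} and \eqref{C0},
$$0\le Q_v[\phi_1]+C_1,\qquad C_1=(1+2\lambda)N^2C_0 .$$
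So $Q_v[\phi]\ge-C_1\|\phi\|^2$ on $\cD_v=\cD_{v_\rho}$. The interaction is non-negative, hence $E_{N-1}\ge-NC_1$ and $\mu\le2C_0+NC_1$. Since $v-\mu=v_\rho-e_\eps$, we can take $\Lambda=2C_0+(N+1)C_1$.
\end{proof}

\subsection{A stronger estimate}

\begin{prop}\label{prop:L2}
There is a local constant $C$, independent of $\eps$, such that $\int_Be_\eps^2\le C$.
\end{prop}

\begin{proof}
We have $|u|^2\le1+\Lambda$. For real $\eta\in C_c^\infty(5B)$, the inequality \eqref{trace} with $\phi=\eta s$ and Lemma~\ref{lem:local}-a) give
$$\int e\eta^2\rho\le\int\bigl(|\nabla\eta|^2+\Lambda\eta^2\bigr)\rho,\qquad
\int|\nabla(\eta u)|^2\rho\le\int\bigl(|\nabla\eta|^2+e\eta^2\bigr)|u|^2\rho .$$
These bound $e$ and $|\nabla u|^2$ in $L^1(4B)$. Since $\nabla\psi=s(\nabla u+bu)$, Lemma~\ref{lem:local}-b) then yields
\begin{equation}\label{apriori}
\int_{2B}\bigl(e+|\nabla u|^2+|(A+W)u|^2\bigr)\le C .
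\end{equation}
Lemma~\ref{lem:local}-c), with $\varphi=\zeta/s$ and $\zeta\in C_c^\infty(\R^3;\fH)$, shows that
\begin{equation}\label{GL}
-\Delta u=eu+F,\qquad F=2b\cdot\nabla u-(A+W)u .
\end{equation}

We claim that $u\in H^2_\loc$. Let $\eta\in C^\infty_c(2B)$ and $P=\kappa-\Delta-2\un_{2B}\,b\cdot\nabla$. As $u$ and $e$ are bounded, $P(\eta u)\in L^2$. The function $\un_{2B}|b|^2$ is form small. Hence for large $\kappa$ the operator $P$ is invertible from $H^2$ to $L^2$, by a Neumann series, and it is injective on $H^1$, by coercivity. The claim follows.

Let $\theta$ be the absolute constant of Proposition~\ref{prop:GL}. By \eqref{trace} and the form smallness of $|b|^2$, there is a local constant $\Lambda'$ such that
$$\forall\phi\in H^1_c(2B)\colon\quad\int e|\phi|^2\le(1+\theta)\|\nabla\phi\|^2+\Lambda'\|\phi\|^2 .$$
We apply Proposition~\ref{prop:GL} to \eqref{GL}, with $t^2=1+\eps\mu$ and with $\eta\in C^\infty_c(2B)$ equal to $1$ on $B$. By \eqref{apriori},
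$$\int\eta^2\bigl(|\nabla^2u|^2+e^2\bigr)\le C+C\int|b|^2\eta^2|\nabla u|^2 .$$
Finally we use \eqref{small} for $|b|^2$ with $\phi=\eta|\nabla u|$. It shows that the last term is at most $\frac12\int\eta^2|\nabla^2u|^2+C$.
\end{proof}

\section{The $v$-representability problem}

We first prove Theorem~\ref{thm:A}, through the implications i)$\Rightarrow$iii)$\Rightarrow$ii)$\Rightarrow$i).

\subsection{The necessary condition}

\begin{prop}\label{prop:nec}
If an admissible potential $v$ represents the positive density $\rho$, then properties {\rm iii)} and {\rm ii)} of Theorem~\ref{thm:A} hold. If moreover $v$ is form small and \eqref{H} holds, then $|b|^2$ is form small.
\end{prop}

\begin{proof}
We use the notation of \S\ref{sub:slice} and set $s_0=\sup_{5B}s$. All the constants below are local. Lemma~\ref{lem:local}-a), \eqref{small} and the Poincar\'e inequality give
\begin{equation}\label{cacc}
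\forall\zeta\in C_c^\infty(5B;\R)\colon\quad\|\nabla(\zeta\psi)\|\le Cs_0\|\nabla\zeta\| .
\end{equation}
By Lemma~\ref{lem:local}-b), it follows that $\|f\|_{L^2(2B)}\le Cs_0$. Let $a(R)$ be the best constant such that $|v[\phi,\phi']|\le a(R)\|\nabla\phi\|\|\nabla\phi'\|$ on $H^1_c(B(x_0,R))$. By \eqref{small}, the Poincar\'e inequality and polarization, $a(R)\le\eps+C(5B,\eps)R^2$ for every $\eps>0$ and $R\le 1$. So $a(R)\to0$ as $R\to0$.

Let $r\le1/16$ and $R=\sqrt r$. Let $\cU\subset B(x_0,r)$ be open and let $\beta\in C_c^\infty(\cU;\fH^3)$. We take $\varphi=\varphi_\beta$ and $h$ from Proposition~\ref{prop:factor}. Let $\eta\in C_c^\infty(B(x_0,R))$ be a standard cut-off function equal to $1$ on $B(x_0,R/2)$. Since $\Delta\varphi=\dive\beta$,
$$\int\la\nabla\psi,\beta\ra=\int\la\nabla(\eta^2\psi),\nabla\varphi\ra
=\int\la\nabla\psi,\nabla(\eta^2\varphi)\ra+\int\la\psi,\,2\nabla\eta^2\cdot\nabla\varphi+\varphi\Delta\eta^2\ra .$$
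On the support of $\nabla\eta$ we have $|\varphi|+R|\nabla\varphi|\le CR^{-2}\|\beta\|_{L^1}$. By \eqref{vol}, the last integral is therefore bounded by $Cs_0(r/R)\capa(\cU)^{1/2}\|\beta\|$.

For the other one, Lemma~\ref{lem:local}-c) and \eqref{moll} give the factorization
$$\int\la\nabla\psi,\nabla(\eta^2\varphi)\ra=-v\bigl[\eta h\psi,\eta\varphi/h\bigr]+\int\eta h\,\la f,\eta\varphi/h\ra .$$
By the Sobolev inequality, multiplication by $\eta$ is bounded on $\dot H^1$, uniformly in $R$. Hence \eqref{cacc} and Proposition~\ref{prop:factor} give
$$\|\nabla(\eta h\psi)\|\le Cs_0\capa(\cU)^{1/2},\qquad\|\eta h\|_{L^3}\le CR^{1/2}\capa(\cU)^{1/2},$$
$$\|\eta\varphi/h\|_{L^6}+\|\nabla(\eta\varphi/h)\|\le C\|\beta\| .$$
Taking the supremum over $\beta$, we obtain
$$\int_\cU|\nabla\psi|^2\le Cs_0^2\bigl(a(\sqrt r)+r^{1/4}\bigr)^2\capa(\cU).$$
Since $|\nabla s|\le|\nabla\psi|$, we conclude that $\int_\cU|b|^2\le\omega(r)\capa(\cU)$. Here $\omega(r)\to0$ locally uniformly in $x_0$, and uniformly in the uniform case. This is iii).

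To deduce ii) from iii), take a partition of unity $\sum_j\zeta_j^2=1$ subordinate to balls of radius $r$, with $\sum_j|\nabla\zeta_j|^2\le Cr^{-2}$. We apply \eqref{mazya} to the restriction of $|b|^2$ to each of these balls. For $\phi$ supported in a fixed ball, or anywhere in the uniform case,
\[\int|b|^2|\phi|^2\le4\omega(r)\sum_j\|\nabla(\zeta_j\phi)\|^2\le4\omega(r)\bigl(\|\nabla\phi\|^2+Cr^{-2}\|\phi\|^2\bigr).\qedhere\]
\end{proof}

\subsection{Existence of the potential}

\begin{prop}\label{prop:ex}
Let $\rho$ be a positive density such that $|b|^2$ is locally form small. Then $\rho$ is represented by an admissible potential $v_\rho-e$, with $0\le e\in L^2_\loc$. If $|b|^2$ is form small and \eqref{H} holds, then $e\in L^2_\ul$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:compact} and Proposition~\ref{prop:L2}, along a sequence $\eps\to0$ we have $\Gamma_\eps\to\Gamma$ in trace norm and $e_\eps\to e$ weakly in $L^2_\loc$. In the uniform case $e\in L^2_\ul$. The bound $\mathcal F_\eps(\Gamma_\eps)\le C_0$ gives $\rho_\Gamma=\rho$ and $\cE_{v_\rho}(\Gamma)\le C_0$. The kinetic energy of $\Gamma$ is finite, because the associated function $\psi$ satisfies $\nabla\psi-b\psi\in L^2$ and $|b\psi|=|\nabla s|\in L^2$.

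The inequality \eqref{trace} passes to the limit on $C^\infty_c$, and then extends to $\cD_{v_\rho}$. Hence $v=v_\rho-e$ is admissible, $\cD_{v_\rho}\subset\cD_v$, and $\cE_v(\Gamma)=\cE_{v_\rho}(\Gamma)-\int e\rho$. Moreover \eqref{trace} with $\phi=(1-\eta_L)s$ gives
$$\int e_\eps(1-\eta_L)^2\rho\le\int\bigl(|\nabla\eta_L|^2+\Lambda(1-\eta_L)^2\bigr)\rho .$$
The right side does not depend on $\eps$ and tends to $0$ as $L\to\infty$. Therefore $\int e_\eps\rho\to\int e\rho$.

Let $\Gamma'$ be the projection on an antisymmetric function in $H^1_c$, so that $\rho_{\Gamma'}\in L^2_c$. By \eqref{mean}, $\int V_\eps\rho_{\Gamma'}=\int e_\eps(\rho-\rho_{\Gamma'})$. Hence \eqref{EN} implies
$$\cE_{v_\rho}(\Gamma')+\int e_\eps(\rho-\rho_{\Gamma'})\ge\cE_{v_\rho}(\Gamma_\eps).$$
In the limit we get $\cE_v(\Gamma')\ge\cE_v(\Gamma)$. So $\Gamma$ is a ground state of $H^N_v$.
\end{proof}

\subsection{Uniqueness}
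The argument begins as in \cite{HK}. The positivity of $\rho$ then replaces unique continuation, as it does in the work of Lammert \cite{Lam}.

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
Suppose that $v$ and $v'$ represent $\rho$, with ground states $\Gamma$ and $\Gamma'$. Lemma~\ref{lem:same}, applied to $v$ and to $v'$, gives $\cE_0(\Gamma)=\cE_0(\Gamma')$. Hence $\Gamma$ is a ground state for both potentials. By Proposition~\ref{prop:LPS} and Lemma~\ref{lem:local}-b),
$$d:=v'-v=\mu'-\mu+\la Au-A'u,u\ra\in L^2_\loc .$$
Subtracting the two eigenvalue equations, we find a constant $c$ such that $\bigl(\sum_id(x_i)-c\bigr)\Psi_k=0$ almost everywhere, for every $k$.

For $a\in\R$, let $P_a$ be the orthogonal projection of $\fH$ given by multiplication by the indicator function of $\{c-\sum_{j\ge2}d(x_j)<a\}$. For almost every $x$ we have $P_au(x)=\un_{\{d<a\}}(x)\,u(x)$. Thus $\un_{\{d<a\}}=|P_au|$ belongs to $H^1_\loc(\R^3)$, and so it is constant. This holds for every $a$, hence $d$ is constant.
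\end{proof}

\subsection{Potentials in Lebesgue spaces}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We prove b), and indicate at the end the change needed for a).

\smallskip\noindent\textbf{First step: reduction.}
Suppose that $v_\rho\in L^p+L^\infty$. By mollification, the identity $Q_{v_\rho}[\phi]=\int|\nabla\phi-b\phi|^2$ holds for all bounded $\phi\in H^1_c$. Hence $Q_{v_\rho}\ge0$, and $Q_{v_\rho}[\eta_Ls]=\int|\nabla\eta_L|^2\rho\to0$. This means that $v_\rho$ represents $\rho/N$ for one particle. By Proposition~\ref{prop:nec}, $|b|^2$ is form small. The same proposition gives this conclusion if we suppose instead that $\rho$ is represented by a potential in $L^p+L^\infty$.

In both cases, by Propositions~\ref{prop:ex} and~\ref{prop:LPS} and by uniqueness, $\rho$ is represented by
$$v=v_\rho+\mu-e,\qquad e=|\nabla u|^2+\la(A+W)u,u\ra\in L^2_\ul .$$
One of $v$ and $v_\rho$, which we call $w$, is in $L^p+L^\infty$. In particular $v\in L^{3/2}+L^2_\ul$ is form small, and we are in the uniform case. It remains to prove that $e\in L^p+L^\infty$.

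\smallskip\noindent\textbf{Second step: a pointwise bound.}
Let $T=(A+1)^{1/2}$. Hardy's inequality and \eqref{locH1}, used in each of the variables $x_2,\dots,x_N$, give $|W(y)\xi|\le C|T\xi|$ for $y\in2B$ and $\xi$ in the domain of $T$. Since $1\le|Tu|^2\le1+e$, we have on $2B$
\begin{equation}\label{WT}
|Wu|\le C(1+e),\qquad e\le C\bigl(|\nabla u|^2+|Tu|^2\bigr)\le\frac C\rho\bigl(|\nabla\psi|^2+|T\psi|^2\bigr).
\end{equation}
Let $\eta\in C_c^\infty(2B)$ be equal to $1$ on $\frac32B$. By Lemma~\ref{lem:local}-c),
$$(-\Delta+T^2)(\eta\psi)=f_1:=\eta(\mu+1-v-W)\psi-2\nabla\eta\cdot\nabla\psi-\psi\Delta\eta\in L^{3/2}_c .$$
By the spectral theorem, $\eta\psi=\cG*f_1$, where
$$\cG(x)=\frac{\exp(-|x|T)}{4\pi|x|},\qquad\|\nabla\cG(x)\|_{\fH\to\fH^3}+\|T\cG(x)\|_{\fH\to\fH}\le\frac C{|x|^2}.$$
The terms of $f_1$ containing derivatives of $\eta$ vanish on $\frac32B$, and by \eqref{cacc} their $L^1$ norm is at most $Cs_0$. Hence for almost every $x\in B$,
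$$|\nabla\psi(x)|+|T\psi(x)|\le Cs_0\Bigl(1+\int_{2B}\frac{|v(y)|+|Wu(y)|}{|x-y|^2}\,dy\Bigr).$$
Set $J(x)=|x|^{-2}\un_{\{|x|<3\}}$ and $\cT g=(J*|g|)^2$. Using \eqref{WT} and $|v|\le|w|+e+|\mu|$, we obtain
\begin{equation}\label{boot}
e\le C\bigl(1+\cT w+\cT e\bigr),
\end{equation}
with a local constant.

\smallskip\noindent\textbf{Third step: iteration.}
We have $\cT(g+g')\le2\cT g+2\cT g'$. By the Young and Hardy--Littlewood--Sobolev inequalities, $\cT$ maps
$$L^p\to L^p\ \ (3/2\le p\le\infty),\qquad L^2_\ul\to L^3_\ul,\qquad L^3_\ul\to L^4_\ul,\qquad L^4_\ul\to L^\infty .$$
Starting from $e\in L^2_\ul$, three applications of \eqref{boot} give $e\in L^p+L^3_\ul$, then $e\in L^p+L^4_\ul$, and finally $e\in L^p+L^\infty$. This proves b).

For a), the first step gives $w\in L^p_\loc$ and $e\in L^2_\loc$, and \eqref{boot} holds with a locally bounded constant. Since $J$ has compact support, the same iteration in the spaces $L^r_\loc$ gives $e\in L^p_\loc$.
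\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KS}]
By the Kato--Rellich theorem the domain of $H_v^N$ is contained in $H^2$. So $\psi\in H^2(\R^3;\fH)$, and $\rho=|\psi|^2$ is continuous. Having no zero, it is a positive density. Theorem~\ref{thm:B}-a) with $\lambda=1$ gives $v_\rho\in L^2_\loc$. The same theorem with $\lambda=0$ gives the potential, and Theorem~\ref{thm:A} gives its uniqueness.
\end{proof}

\appendix
\section{An $L^2$ estimate for Ginzburg--Landau systems}

The following statement holds in every dimension. It is a Ginzburg--Landau version of the argument used in \cite{SU} for stable harmonic maps; compare \cite{KSt}.

\begin{prop}\label{prop:GL}
There are constants $\theta\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $\Omega\subset\R^n$ be open, and let $\eps>0$, $t\ge1$ and $\Lambda\ge0$. Let $u\in H^2_\loc(\Omega;\fH)$ satisfy
$$-\Delta u=eu+F,\qquad e=\frac{t^2-|u|^2}{\eps}\ge0,$$
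and suppose that
\begin{equation}\label{stab}
\forall\phi\in H^1_c(\Omega)\colon\quad\int e|\phi|^2\le(1+\theta)\|\nabla\phi\|^2+\Lambda\|\phi\|^2 .
\end{equation}
Then for every real $\eta\in C_c^\infty(\Omega)$,
$$\int\eta^2\bigl(|\nabla^2u|^2+e^2\bigr)\le C\int\eta^2|F|^2+C\int\bigl(|\nabla\eta|^2+\Lambda\eta^2\bigr)\bigl(|\nabla u|^2+t^2e\bigr).$$
\end{prop}

We set
$$g=|\nabla u|,\qquad k=\sqrt\eps\,e,\qquad m=\max(g,k).$$
These functions are in $H^1_\loc$. We have $|\nabla g|\le|\nabla^2u|$, $k^2\le t^2e$ and $\nabla|u|^2=-\sqrt\eps\,\nabla k$. The proof starts with a refined Kato inequality.

\begin{lem}\label{lem:kato}
Almost everywhere in $\Omega$,
$$|\nabla m|^2\le C\bigl(|\nabla^2u|^2-|\nabla g|^2+|\nabla k|^2+|F|^2\bigr).$$
\end{lem}

\begin{proof}
Almost everywhere on $\{g\le k\}$ we have $\nabla m=\nabla k$. On $\{g>k\}$ we have $\nabla m=\nabla g$, and we define
$$R_{ij}=\partial_i\partial_ju-\frac{\partial_ig}{g}\,\partial_ju .$$
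Since $g\,\partial_ig=\sum_j\la\partial_i\partial_ju,\partial_ju\ra$, we have $|R|^2=|\nabla^2u|^2-|\nabla g|^2$. By the symmetry of the Hessian,
\begin{align*}
g\,\partial_ig&=\sum_j\la R_{ji},\partial_ju\ra+\Bigl\la\partial_iu,\sum_j\frac{\partial_jg}g\,\partial_ju\Bigr\ra\\
&=\sum_j\la R_{ji},\partial_ju\ra+\Bigl\la\partial_iu,\Delta u-\sum_jR_{jj}\Bigr\ra .
\end{align*}
The equation gives $\la\partial_iu,\Delta u\ra=\frac12k\,\partial_ik-\la\partial_iu,F\ra$. Dividing by $g>k$, we get $|\nabla g|\le C|R|+|\nabla k|+|F|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GL}]
In this proof $C$ depends only on $n$, and not on $\theta\in(0,1)$. We introduce the finite quantities
$$X=\int\eta^2|\nabla^2u|^2,\qquad Y=\int\eta^2|\nabla k|^2,\qquad G=X-\int\eta^2|\nabla g|^2\ge0,$$
$$Z=\int\eta^2|F|^2+\int\bigl(|\nabla\eta|^2+\Lambda\eta^2\bigr)m^2,\qquad\cR=Z+\sqrt{(X+Y)Z}.$$
Two integrations by parts give $X\le\int\eta^2|\Delta u|^2+C\cR$. By the equation, $\int\eta^2|\Delta u|^2\le\int\la-\Delta u,\eta^2eu\ra+C\cR$. Moreover
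$$\int\la-\Delta u,\eta^2eu\ra=\int\eta^2eg^2-\frac12\int\nabla k\cdot\nabla(\eta^2k).$$
Hence
\begin{equation}\label{bochner}
X+\tfrac12Y\le\int\eta^2eg^2+C\cR .
\end{equation}

We use \eqref{stab} twice. With $\phi=\eta g$ it gives $\int\eta^2eg^2\le(1+\theta)(X-G)+C\cR$. By \eqref{bochner},
$$G+\tfrac12Y\le\theta X+C\cR .$$
With $\phi=\eta m$, and by Lemma~\ref{lem:kato}, it then gives
$$\int\eta^2em^2\le C(G+Y+Z)\le C\theta X+C\cR .$$
Since $g\le m$, we can insert this in \eqref{bochner}:
$$X+Y+\int\eta^2em^2\le C\theta X+CZ+C\sqrt{(X+Y)Z}.$$
We choose $\theta$ so that $C\theta\le1/2$. The left side is then at most $CZ$. To conclude, we note that $m^2\le g^2+t^2e$ and
\[e^2\le t^2e^2=e^2|u|^2+\eps e^3=|\Delta u+F|^2+ek^2 .\qedhere\]
\end{proof}

\end{document}
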